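\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}

\title{Multiplicity growth for the first eigenvalue of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed hyperbolic $7$-manifolds whose first Laplace eigenvalue has multiplicity $\gg \Vol^{4/7}$, which passes the square root barrier in constant curvature. In every odd dimension $n \ge 7$, the construction gives manifolds of unbounded volume with first eigenvalue exactly $2(n-3)$.
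\end{abstract}

\maketitle

\section{Introduction}

Let $\bH^n$ be real hyperbolic $n$-space with curvature $-1$, and let $Y$ be a closed connected manifold covered by $\bH^n$. We write $\lambda_1(Y)$ for the smallest positive eigenvalue of the Laplacian on functions, and $m_1(Y)$ for its multiplicity. The isometry group of $Y$ has order $O_n(\Vol(Y))$, so its irreducible representations have dimension $O_n(\Vol(Y)^{1/2})$. This is therefore the largest multiplicity that can be forced by symmetry, and we consider the problem of whether $m_1(Y)$ can grow faster.

For surfaces of genus $g$, Colin de Verdi\`ere \cite{C} conjectured a formula for the maximal multiplicity which has order $g^{1/2}$, and Colbois and Colin de Verdi\`ere \cite{CC} reached this order with hyperbolic metrics. The formula fails in genera $10$, $17$ and $37$ \cite{FGPP}, but these examples do not bear on the order of growth. The upper bound of Letrouit and Machado \cite{LM} for negatively curved surfaces of bounded geometry is only slightly sublinear. The same square root barrier arises for graphs of bounded degree, where Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} ask whether it can be passed. We know of no earlier sequence of closed hyperbolic manifolds of a fixed dimension on which $m_1/\Vol^{1/2}$ is unbounded. The case $n = 7$ of the following theorem provides one, with a power gain.

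\begin{theorem}
\label{main}
Let $n \ge 7$ be odd. There is a closed hyperbolic $n$-manifold with a normal cover $Y(p)$ of degree $\asymp p^{n(n+1)/2}$ for every large prime $p$, such that
\[
\lambda_1(Y(p)) = 2(n-3) \quad \text{and} \quad m_1(Y(p)) \gg \Vol(Y(p))^{4/n}.
\]
In particular, when $n = 7$ we have $\lambda_1(Y(p)) = 8$ and $m_1(Y(p)) \gg \Vol(Y(p))^{4/7}$.
\end{theorem}

The value of $\lambda_1$ is of interest in every dimension. Bergeron and Clozel \cite{BC} prove that $\lambda_1 \ge n-2$ for congruence manifolds of classical type with $n \ge 4$. By the work of Burger, Li and Sarnak \cite{BLS}, this is attained in congruence covers whenever there is a closed totally geodesic hypersurface. For large odd $n$, Theorem \ref{main} nearly doubles this spectral gap.

We use the theorem of Bergeron and Clozel\footnote{Their theorem is deduced from Arthur's endoscopic classification \cite{A}, and inherits its dependence on the stabilisation of the twisted trace formula, including the weighted fundamental lemmas. We use it as published. It is the only point at which that classification enters.} that the small eigenvalues of these manifolds are all of the form $j(n-1-j)$ with $j \in \Z$. This turns a count of small eigenvalues into an exact multiplicity, and leaves two things to be done. The first is to remove the eigenvalue with $j = 1$ from all of the covers at once. We do this by choosing the level at $2$ to contain the image of the norm one group of a division algebra of degree four, and applying the restriction method of Burger and Sarnak \cite{BS} without disturbing that level. The use of such a local condition to exclude residual representations comes from the construction of Ramanujan complexes in \cite{LSV}. The second is to produce many eigenvalues with $j = 2$. As in \cite{BLS}, they come from totally geodesic submanifolds of codimension two. When $n = 7$, the lifts of one such submanifold number only about $\Vol^{13/28}$, so we use a growing family of overlapping submanifolds, and control the overlaps by a second moment estimate.

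We remark that our test functions are theta series with a compactly supported kernel. The growth of cohomological theta lifts was studied by representation-theoretic methods in \cite{CM}. Our method needs an exceptional eigenvalue, and it says nothing about hyperbolic surfaces.

\section{Notation}

We fix $n = 2k-1$ with $k \ge 4$. Implied constants may depend on $n$ and on the other fixed data chosen below, but not on the prime $p$, which is always assumed to be large.

\subsection{Division algebras}

Let $B$ be the central division algebra of degree $4$ over $\Q$ with invariants $1/4$ at $2$ and $3$, $1/2$ at infinity, and $0$ elsewhere. Let $H = SL_1(B)$. The group $H(\Q_2)$ is compact, and $H(\R) = SL_2(\mathbf H) \simeq \operatorname{Spin}(5,1)$, where $\mathbf H$ denotes Hamilton's quaternions.

Let $D$ be the quaternion algebra with Brauer class $2[B]$. It is a division algebra, ramified exactly at $2$ and $3$. Let $\cO \subset D$ be a maximal order, and $x \mapsto \overline{x}$ the standard involution. If $X$ is a matrix over $D$, we put $X^* = {}^t\overline{X}$. We fix an isomorphism $D \otimes \R \simeq M_2(\R)$, and let $|x|$ be the Hilbert--Schmidt norm. Then $|xy| \le |x||y|$, $|\overline{x}| = |x|$ and $|\Nrd x| \le |x|^2/2$. In particular, nonzero elements of $\cO$ have norm at least $1$. For a vector or matrix over $D \otimes \R$, we let $|\cdot|$ denote the largest norm of an entry. Hadamard's inequality gives
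\begin{equation}
\label{hadamard}
|\Nrd M| \le |M|^4 \quad \text{for } M \in M_2(D).
\end{equation}

\subsection{Orthogonal groups}

Given nonzero $a_1, \ldots, a_k \in \cO$ of trace zero, we define a skew-Hermitian form on the space $W = D^k$ of column vectors by
\[
h(x,y) = \sum_{i=1}^k \overline{x}_i a_i y_i.
\]
Let $G$ be the $\Q$-group of isometries of $h$ of reduced norm $1$. It is an inner form of a quasi-split special orthogonal group in $2k$ variables.

Over any ring that splits $\cO$ we have $\overline{x} = J \, {}^t x J^{-1}$, where $J = \left( \begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix} \right)$. Elements of $W$ then become $2k \times 2$ matrices, and
\[
h(x,y) = J \, {}^t x S y, \quad \text{where} \quad S = \diag(J^{-1} a_1, \ldots, J^{-1} a_k)
\]
is symmetric. The group $G$ becomes $SO(S)$, acting by left multiplication.

We now choose the $a_i$. The exterior square gives an isogeny from $H$ to the special orthogonal group of an orthogonal involution on $M_3(D)$, and this involution is adjoint to a skew-Hermitian form (\cite{KMRT}, Sections 15.D and 26.B, and Theorem 4.2). We let $a_1, a_2, a_3$ be a diagonalisation of that form, scaled to be integral. After changing all three signs if necessary, the corresponding real quadratic form has signature $(5,1)$. For $i \ge 4$ we choose $a_i$ so that the real matrix $J^{-1} a_i$ is positive definite. We obtain a homomorphism $\iota : H \to G$ with finite kernel, such that
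\[
G(\R) = SO(n,1) \quad \text{and} \quad \iota(H(\R)) = SO(5,1)^0.
\]
A nonzero $x \in W$ has an invertible entry, and so has rank $2$ as a real matrix. As $\R^{n,1}$ contains no totally isotropic plane, $h$ is anisotropic, and hence so is $G$.

We write $G^0 = G(\R)^0$, and fix a point $o$ in the copy of $\bH^5 \subset \bH^n$ preserved by $\iota(H(\R))$.

\subsection{Congruence covers}

Let $\Sigma$ be the set of primes dividing $6 \prod_i \Nrd a_i$. We define a compact open subgroup $K = \prod_\ell K_\ell$ of $G(\A_f)$. For $\ell \notin \Sigma$, let $K_\ell \simeq SO(S, \Z_\ell)$ be the stabiliser of $\cO_\ell^k$. For $\ell \in \Sigma$, choose $K_\ell$ inside the kernel of the spinor norm, in such a way that $K_3$ is torsion free and
\begin{equation}
\label{level2}
\iota(H(\Q_2)) \subseteq K_2.
\end{equation}
This is possible because $H(\Q_2)$ is compact and $H$ is simply connected.

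Let $\Gamma = G(\Q) \cap K$. The spinor norm of an element of $\Gamma$ has even valuation at every prime and is a square in $\Q_2$, so it is trivial. It follows that $\Gamma$ is a torsion free cocompact lattice in $G^0$. We fix a $\Gamma$-stable $\Z$-lattice $L \subseteq \cO^k$ with $L_\ell = \cO_\ell^k$ for all $\ell \notin \Sigma$.

For $p \notin \Sigma$, we identify $\cO/p\cO$ with $M_2(\F_p)$, and $L/pL = (\cO/p\cO)^k$ with the space of $2k \times 2$ matrices over $\F_p$. Let $K(p) \subset K$ and $\Gamma(p) \subset \Gamma$ be the kernels of the action on $L/pL$, and define
\[
Y(p) = \Gamma(p) \backslash \bH^n, \quad Q = \Gamma/\Gamma(p).
\]
By strong approximation for the spin cover of $G$, the group $Q$ has index at most $2$ in $SO(S, \F_p)$. Therefore
\begin{equation}
\label{vol}
\Vol(Y(p)) \asymp |Q| \asymp p^{k(2k-1)}, \quad \text{and} \quad \Vol(Y(p))^{4/n} \asymp p^{4k}.
\end{equation}

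\subsection{Measures and spherical functions}

All compact quotients are given their invariant probability measures, and $\E$ denotes the average over a finite set. Let $g_t \in \iota(H(\R))$ be the translation by $t \ge 0$ along a fixed geodesic of $\bH^5$ through $o$.

Let $\varphi_{d,s}(t)$ be the spherical function on $\bH^d$ with eigenvalue $s(d-1-s)$. We shall use two standard facts, valid for fixed $0 < s < (d-1)/2$. First,
\begin{equation}
\label{spherical}
\varphi_{d,s}(t) \asymp_s e^{-st}.
\end{equation}
Second, every spherical function with eigenvalue at least $s(d-1-s)$ is bounded in absolute value by $\varphi_{d,s}$.

\section{The exceptional spectrum}

This section contains the input that we need from the theory of automorphic forms.

\subsection{The group $G$}

The following is a slightly weakened form of Th\'eor\`eme 1.3 of \cite{BC}.

\begin{theorem}[Bergeron--Clozel]
\label{BC}
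Let $G'$ be an inner form of a quasi-split special orthogonal group over $\Q$, with $G'(\R) = SO(n,1)$. If $\Gamma' \subset G'(\Q)$ is a torsion free congruence subgroup, the spectrum of the Laplacian on $\Gamma' \backslash \bH^n$ is contained in
\[
\{ j(n-1-j) : j \in \Z, \ 0 \le j < (n-1)/2 \} \cup [ (n-1)^2/4 - 1/4, \infty).
\]
\end{theorem}

\subsection{The group $H$}

We shall use the following four results.

\begin{enumerate}
\item[(a)] Every irreducible constituent of $L^2(H(\Q) \backslash H(\A))$ occurs in the restriction of a unitary automorphic representation $\pi$ of $B^\times(\A)$ \cite{LS}.

\item[(b)] For each such $\pi$ there is a discrete automorphic representation $\Pi$ of $GL_4(\A)$ such that, at every place $v$, the characters of $\pi_v$ and $\Pi_v$ agree up to a constant sign on corresponding regular semisimple classes (\cite{BR}, Theorem 18.1).

\item[(c)] A discrete representation of $GL_4(\A)$ is one dimensional, or cuspidal, or the Langlands quotient of $\tau \nu^{1/2} \times \tau \nu^{-1/2}$ with $\tau$ unitary cuspidal on $GL_2(\A)$ \cite{MW}. Here $\nu = |\det|$, and $\times$ denotes normalised induction.

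\item[(d)] If $\Pi$ is unitary cuspidal on $GL_4(\A)$, then $\Pi_\infty$ is the full induced representation $\delta_1 \nu^{x_1} \times \cdots \times \delta_r \nu^{x_r}$, where the $\delta_i$ are unitary and square integrable modulo the centre, and the $x_i$ are real with $|x_i| \le 1/2 - 1/17$. This is the bound of Luo, Rudnick and Sarnak \cite{LRS}, extended to ramified places in Section 3 of \cite{MS}.
\end{enumerate}

We put $s_0 = 19/17$. All that matters about this number is that it lies between $1$ and $2$.

\begin{prop}
\label{Hgap}
Let $U \subset H(\A_f)$ be a compact open subgroup containing $H(\Q_2)$. Every nonzero eigenvalue of the Laplacian on $(H(\Q) \cap U) \backslash \bH^5$ is at least $s_0(4-s_0)$.
\end{prop}

\begin{proof}
Suppose that $s(4-s)$ is an eigenvalue, with $0 < s < 2$. There is then a constituent $\sigma$ of $L^2(H(\Q) \backslash H(\A))$ such that $\sigma_2$ is trivial and $\sigma_\infty$ is spherical with this eigenvalue. Let $\pi$ and $\Pi$ be given by (a) and (b). As $GL_2(\mathbf H) = \R_{>0} \times SL_2(\mathbf H)$, the restriction of $\pi_\infty$ is $\sigma_\infty$. In particular, $\Pi$ is not one dimensional.

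The representation $\pi_2$ has a vector fixed by $H(\Q_2)$, so it is one dimensional, and its local Jacquet--Langlands transfer is a twist of the Steinberg representation $\operatorname{St}_4$. Thus the character of $\Pi_2$ agrees, up to sign, with that of a twist of $\operatorname{St}_4$ on the regular elliptic set. We claim that this rules out the third case of (c). Recall that characters of properly induced representations vanish on the regular elliptic set. There are three possibilities for $\tau_2$; see \cite{T, Z} for the decompositions used.

\begin{itemize}
\item If $\tau_2 = \chi_1 \times \chi_2$, then $\Pi_2 = (\chi_1 \circ \det) \times (\chi_2 \circ \det)$, and its elliptic character vanishes.

\item If $\tau_2 = \chi \operatorname{St}_2$, then $\Pi_2 = \tau_2 \nu^{1/2} \times \tau_2 \nu^{-1/2} - \chi \operatorname{St}_3 \times \chi$ in the Grothendieck group, and its elliptic character again vanishes.

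\item If $\tau_2$ is supercuspidal, then $\Pi_2 = \tau_2 \nu^{1/2} \times \tau_2 \nu^{-1/2} - \delta$, where $\delta$ is square integrable and is not a twist of $\operatorname{St}_4$. This contradicts the linear independence of the elliptic characters of the discrete series.
\end{itemize}

Therefore $\Pi$ is cuspidal, and we may apply (d). Regular semisimple classes in $GL_2(\mathbf H)$ correspond to classes in $GL_4(\R)$ with no real eigenvalue. The character of $\Pi_\infty$ would vanish on these if some $\delta_i$ were a representation of $GL_1(\R)$. It follows that $\Pi_\infty = \delta_1 \nu^x \times \delta_2 \nu^{-x}$, where $\delta_1$ and $\delta_2$ are discrete series of $GL_2(\R)$ and $|x| \le 1/2 - 1/17$. By the formula for induced characters,
\[
\pi_\infty = \delta_1' \Nrd^x \times \, \delta_2' \Nrd^{-x},
\]
where $\delta_i'$ is the unitary representation of $\mathbf H^\times$ corresponding to $\delta_i$. As $\sigma_\infty$ is spherical, the $\delta_i'$ are unitary characters. The element $\diag(e^{t/2}, e^{-t/2})$ translates by $t$ in $\bH^5$, and the inducing character takes the value $e^{(2x+iy)t}$ on it for some $y \in \R$. The Laplace eigenvalue is therefore $4 - (2x+iy)^2$. Comparing this with $s(4-s) = 4 - (2-s)^2$ gives $s = 2 - 2|x| \ge s_0$.
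\end{proof}

\section{Proof of Theorem \ref{main}}

We put $\lambda = 2(n-3)$.

\subsection{The spectral gap}

We first prove that
\begin{equation}
\label{spec}
\text{the spectrum of } Y(p) \text{ is contained in } \{0, \lambda\} \cup [\lambda + 3/4, \infty).
\end{equation}
By Theorem \ref{BC}, it suffices to show that $n-2$, the value with $j = 1$, is not an eigenvalue. We follow the argument of \cite{BS}, using only those Hecke operators that preserve the condition (\ref{level2}).

Let $\Lambda$ be the group of $\gamma \in G(\Q) \cap G^0$ whose image in $G(\Q_2)$ lies in $K_2$. It contains $\Gamma$, and it is dense in $G^0$ by weak approximation for the spin cover. For $\gamma \in \Lambda$, the compact open subgroup
\[
U_\gamma = \iota^{-1}(\gamma^{-1} K(p) \gamma) \subset H(\A_f)
\]
contains $H(\Q_2)$. Let $\mu_\gamma$ be the probability measure on $\Gamma(p) \backslash G^0$ obtained by pushing forward the invariant measure on $(H(\Q) \cap U_\gamma) \backslash H(\R)$ under $b \mapsto \gamma \iota(b)$.

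We claim that the Haar measure on $\Gamma(p) \backslash G^0$ is a weak limit of countable convex combinations of the $\mu_\gamma$. For $\gamma \in \Lambda$, define
\[
T_\gamma \phi(g) = \E_{\delta \in \Gamma(p) \backslash \Gamma(p) \gamma \Gamma(p)} \, \phi(\delta g).
\]
Let $T = \sum_{\gamma \in \Lambda} c_\gamma T_\gamma$, where $c_\gamma = c_{\gamma^{-1}} > 0$, $\sum c_\gamma = 1$ and $c_1 \ge 1/2$. Then $T$ is self-adjoint and $0 \le T \le 1$, so $T^i \phi$ converges in $L^2$ as $i \to \infty$. Suppose that $\phi$ is real and continuous. As $T$ commutes with right translations and does not increase the supremum norm, the functions $T^i \phi$ are bounded and equicontinuous. They therefore converge uniformly to a continuous $T$-invariant function. The subset of $G^0$ on which this function attains its maximum is closed and stable under $\Lambda$, so the function is constant, and equal to $\int \phi$. The measures $\phi \mapsto \mu_1(T^i \phi)$ thus converge to Haar measure. They are convex combinations of the required kind, because $\mu_{\gamma'}(T_\gamma \phi) = \E_\delta \, \mu_{\delta \gamma'}(\phi)$. This proves the claim.

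Now suppose that $f$ is a real eigenfunction on $Y(p)$ with eigenvalue $n-2$ and $\|f\|_2 = 1$. Lift it to $\Gamma(p) \backslash G^0$ and put $f_t(g) = f(g g_t)$, so that $\int f f_t = \varphi_{n,1}(t)$. The function $b \mapsto f(\gamma \iota(b))$ descends to $(H(\Q) \cap U_\gamma) \backslash \bH^5$. Expanding it in eigenfunctions and applying Proposition \ref{Hgap}, we obtain
\[
| \mu_\gamma(f f_t) - \mu_\gamma(f)^2 | \le \|f\|_\infty^2 \, \varphi_{5,s_0}(t)
\]
for all $\gamma \in \Lambda$. We average this over the convex combinations above, and pass to a subsequence along which the averages of $\mu_\gamma(f)^2$ converge to some $c$. This gives
\[
| \varphi_{n,1}(t) - c | \le \|f\|_\infty^2 \, \varphi_{5,s_0}(t) \quad \text{for all } t \ge 0.
\]
Letting $t \to \infty$ shows that $c = 0$. As $s_0 > 1$, the inequality now contradicts (\ref{spherical}), which proves (\ref{spec}).

\subsection{The multiplicity}

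Let $W^+ \subset W \otimes \R$ be the open set of $2k \times 2$ matrices $x$ for which ${}^t x S x$ is positive definite. The orthogonal complement of the columns of $x \in W^+$ defines a totally geodesic subspace $\bH_x \subset \bH^n$ of codimension two. Let $r(x)$ be its distance from $o$.

The image of Lebesgue measure under $x \mapsto ({}^t x S x, r(x))$ is the product of a measure on positive definite matrices with $\omega(r) \, dr$, where
\[
\omega(r) = \sinh r \, (\cosh r)^{n-2}.
\]
Indeed, right multiplication by $GL_2(\R)$ reduces this to the fibre ${}^t x S x = I$. In an orthonormal basis of $\R^{n,1}$ whose last vector is $o$, let $y \in \R^2$ be the last row of $x$. Then $\|y\| = \sinh r$, and the first $n$ rows form a pair of vectors in $\R^n$ with Gram matrix $I + {}^t y y$. Integrating over these leaves a multiple of $\det(I + {}^t y y)^{(n-3)/2} dy = (\cosh r)^{n-3} dy$, as required.

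The function $\psi_0(r) = (\cosh r)^{3-n}$ satisfies $-(\omega \psi_0')' = \lambda \omega \psi_0$, and both $\psi_0^2 \omega$ and $(\psi_0')^2 \omega$ are $O(e^{(5-n)r})$. After integrating by parts and cutting off, we obtain a nonzero real even function $\psi \in C_c^\infty(\R)$ with
\[
\int_0^\infty (\psi')^2 \omega \, dr \le (\lambda + 1/4) \int_0^\infty \psi^2 \omega \, dr.
\]
Let $\eta \ge 0$ be a nonzero smooth function of compact support on the positive definite $2 \times 2$ matrices. Define
\[
\Phi(x) = \eta({}^t x S x) \psi(r(x)) \quad \text{and} \quad \Psi(x) = \eta({}^t x S x) |\psi'(r(x))|
\]
on $W^+$, and extend them by zero. They are continuous and compactly supported, and $\int \Psi^2 \le (\lambda + 1/4) \int \Phi^2$. For fixed $x$, the function $g o \mapsto \Phi(g^{-1} x)$ is smooth on $\bH^n$, and its gradient has length $\Psi(g^{-1} x)$.

Fix a relatively compact fundamental domain $\cF$ for $\Gamma \backslash G^0$. After rescaling $\eta$, we may assume that $|gx| \le 1$ whenever $g \in \cF$ and $x$ is in the support of $\Phi$. We put
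\[
R = \sqrt{p}/3 \quad \text{and} \quad \cX = \{ x \in \cO^k : 0 < |x| \le R \}.
\]
For each coset $u \in L/pL$, define a smooth function on $Y(p)$ by
\[
F_u(g o) = \sum_{x \in u} \Phi(g^{-1} x / R).
\]
We have $F_u(\gamma z) = F_{\gamma^{-1} u}(z)$ for $\gamma \in \Gamma$. If $g \in \cF$, only vectors $x \in \cX$ contribute to $F_u(go)$ or its gradient, and each coset contains at most one of these. Comparing sums over $L$ with integrals, we obtain
\begin{align*}
\sum_u \|F_u\|_2^2 & = \int_{\cF} \sum_{x \in L} \Phi(g^{-1} x/R)^2 dg = (c_L + o(1)) R^{4k} \int \Phi^2, \\
\sum_u \|\nabla F_u\|_2^2 & = \int_{\cF} \sum_{x \in L} \Psi(g^{-1} x/R)^2 dg = (c_L + o(1)) R^{4k} \int \Psi^2,
\end{align*}
where $c_L^{-1}$ is the covolume of $L$.

Let $P$ be the orthogonal projection of $L^2(Y(p))$ onto the sum of the eigenspaces with eigenvalues $0$ and $\lambda$. By (\ref{spec}),
\[
(\lambda + 3/4) \sum_u \|(1-P) F_u\|_2^2 \le \sum_u \|\nabla F_u\|_2^2 \le (\lambda + 1/2) \sum_u \|F_u\|_2^2,
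\]
and hence $\sum_u \|P F_u\|_2^2 \gg R^{4k} \gg p^{2k}$. Let $\Theta$ be the operator with kernel $\Theta(z,z') = \sum_u F_u(z) F_u(z')$. The Cauchy--Schwarz inequality for the Hilbert--Schmidt norm gives
\begin{equation}
\label{rank}
p^{4k} \ll \Big( \sum_u \|P F_u\|_2^2 \Big)^2 = \tr(P \Theta)^2 \le \rank(P) \, \|\Theta\|_{HS}^2.
\end{equation}

For $q \in Q$, define
\[
M(q) = \# \{ (x, x') \in \cX^2 : x \equiv q x' \bmod p \}.
\]
If $g, g' \in \cF$ and $\gamma, \gamma' \in \Gamma$, we have $|\Theta(\gamma g o, \gamma' g' o)| \le \|\Phi\|_\infty^2 M(\gamma^{-1} \gamma')$. It follows that $\|\Theta\|_{HS}^2 \ll \E_{q \in Q} M(q)^2$. This average is bounded by the next proposition, which we prove in Section \ref{moment}.

\begin{prop}
\label{second}
We have $\E_{q \in Q} M(q)^2 \ll 1$.
\end{prop}

Together with (\ref{rank}), this gives $\rank(P) \gg p^{4k}$. As $Y(p)$ is connected, $\lambda$ is an eigenvalue of multiplicity $\rank(P) - 1 \gg p^{4k}$, and it is the first positive eigenvalue by (\ref{spec}). Theorem \ref{main} now follows from (\ref{vol}).

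\subsection{Quadratic congruences}

The proof of Proposition \ref{second} requires a bound for the number of small vectors with a given Gram matrix modulo $p$. We obtain it by Weyl differencing and the geometry of numbers, in the manner of \cite{D}. We shall often use the following consequence of the fact that $D$ is a division algebra:
\begin{equation}
\label{unit}
\text{if } a \in \cO \text{ and } 0 < |a| \le 2R, \text{ then } a \text{ is invertible modulo } p.
\end{equation}
This holds because $0 < |\Nrd a| \le 2R^2 < p$.

For $j \in \{1, 2\}$, let $\cS_j$ be the space of $j \times j$ matrices $A$ over $\cO/p\cO$ with $A^* = -A$. Its dimension over $\F_p$ is $3$ if $j = 1$, and $10$ if $j = 2$. In this subsection, elements of $\cO^j$ are row vectors. For $A \in \cS_j$, define
\[
L_A = \{ (y,z) \in \cO^j \times \cO^j : z \equiv yA \bmod p \}, \quad N(A) = \# \{ v \in L_A : |v| \le R \}.
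\]

\begin{lemma}
\label{lattices}
We have $\E_{A \in \cS_1} N(A)^2 \ll p$ and $\E_{A \in \cS_2} N(A)^4 \ll p^6$.
\end{lemma}

\begin{proof}
The nondegenerate Hermitian form $\langle (y,z), (y',z') \rangle = z y'^* + y z'^*$ on the left $D$-space $D^{2j}$ takes values in $p\cO$ on $L_A$. On vectors of norm at most $R$, its values have norm at most $4R^2 < p$. The vectors counted by $N(A)$ therefore span a totally isotropic subspace, which has dimension at most $j$ over $D$.

Let $v_1$ be a shortest nonzero vector of $L_A$. If $j = 2$, let $v_2$ be a shortest vector of $L_A$ outside $D v_1$. Put $\ell_i = |v_i|$. As a $\Z$-lattice, $L_A$ has its first four successive minima at least $\ell_1$, its next four at least $\ell_2$ when $j = 2$, and all the others greater than $R$. The usual bound for the number of lattice points in a convex body gives
\begin{equation}
\label{minima}
N(A) \ll \prod_{i \le j} \max(1, R/\ell_i)^4.
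\end{equation}
Isotropic vectors satisfy a nontrivial quadratic equation, so for $\ell \ge 1$ there are $O(\ell^{8j-1})$ of them in $\cO^{2j}$ with norm at most $\ell$.

Suppose that $v = (y,z) \in L_A$ and $0 < |v| \le R$. By (\ref{unit}), $y$ is nonzero and has an entry that is invertible modulo $p$. Thus $y$ is the first row of some $C \in GL_j(\cO/p\cO)$, and $v$ determines the first row of $CAC^*$. It follows that a given such $v$ lies in $L_A$ for a proportion at most $p^{-3}$ of all $A$ if $j = 1$, and at most $p^{-7}$ if $j = 2$. Summing over the dyadic ranges $\ell \le \ell_1 < 2\ell$, with $\ell = 1, 2, 4, \ldots$, we obtain
\begin{align}
\notag
\E_{A \in \cS_1} \max(1, R/\ell_1)^8 & \ll 1 + \sum_\ell (R/\ell)^8 \ell^7 p^{-3} \ll p, \\
\label{first}
\E_{A \in \cS_2} \max(1, R/\ell_1)^{16} & \ll 1 + \sum_\ell (R/\ell)^{16} \ell^{15} p^{-7} \ll p.
\end{align}
The first of these bounds proves the lemma for $j = 1$.

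Let $j = 2$. By (\ref{minima}) and (\ref{first}), the matrices $A$ with $\ell_2 > p^{1/5}$ contribute
\[
\ll p \, (R/p^{1/5})^{16} \ll p^{29/5}
\]
to the average of $N(A)^4$. Suppose that $\ell_2 \le p^{1/5}$, and let $(Y \; Z)$ be the $2 \times 4$ matrix over $\cO$ with rows $v_1$ and $v_2$. It has rank $2$ over $D$, so two of its columns form a matrix $M$ with $\Nrd M \neq 0$. By (\ref{hadamard}) we have $|\Nrd M| < p$, so $M$ is invertible modulo $p$. As $(Y \; Z) \equiv Y (I \; A)$, the matrix $Y$ is also invertible modulo $p$, and so $v_1$ and $v_2$ determine $A$. These $A$ therefore contribute
\[
\ll p^{-10} \sum_{\ell, \ell'} (R^2/\ell \ell')^{16} (\ell \ell')^{15} \ll p^6,
\]
where $\ell$ and $\ell'$ run over the powers of $2$.
\end{proof}

\begin{lemma}
\label{gram}
For any $t \in \cS_1$, the number of $x \in \cX$ with $h(x,x) \equiv t \bmod p$ is $O(p^{2k-3})$. The number of pairs $X, X' \in \cX^2$ whose $2 \times 2$ Gram matrices with respect to $h$ are congruent modulo $p$ is $O(p^{8k-10})$.
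\end{lemma}

\begin{proof}
We may fix all coordinates with index greater than $4$. This can be done in $O(p^{2(k-4)})$ ways in the first problem, and $O(p^{8(k-4)})$ ways in the second. It then suffices to show that, for $T \in \cS_j$ and $b_1, \ldots, b_{4j} \in \{\pm a_1, \ldots, \pm a_4\}$, the number of solutions of
\begin{equation}
\label{congruence}
\sum_{i=1}^{4j} y_i^* b_i y_i \equiv T \bmod p, \quad y_i \in \cO^j, \quad |y_i| \le R,
\end{equation}
is $O(p^5)$ when $j = 1$ and $O(p^{22})$ when $j = 2$.

Fix a smooth compactly supported function $w \ge 0$ on $(D \otimes \R)^j$ which is at least $1$ on the unit ball. Write $e(x) = e^{2\pi i x}$, and for $b$ among the $b_i$ put
\[
S_b(A) = \sum_{y \in \cO^j} w(y/R) \, e( \Trd(b y A y^*)/p ).
\]
The trace pairing on $\cS_j$ is nondegenerate, so the number of solutions of (\ref{congruence}) is at most $\E_{A \in \cS_j} \prod_i |S_{b_i}(A)|$.

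Lift $A$ to a matrix over $\cO$. Squaring and changing variables gives
\[
|S_b(A)|^2 \le \sum_{y \in \cO^j} \Big| \sum_{y' \in \cO^j} w((y+y')/R) \, w(y'/R) \, e( 2 \Trd(b y A y'^*)/p ) \Big|,
\]
where only terms with $|y| \ll R$ are nonzero. Let $\cO^\vee \subseteq \frac{1}{6} \cO$ be the dual of $\cO$ under the trace form. By Poisson summation, the inner sum is
\[
\ll R^{4j} \sum_{\xi \in (\cO^\vee)^j} \big( 1 + R \, |2byA/p + \xi| \big)^{-20}.
\]
The map
\[
(y, \xi) \mapsto \big( 12 \Nrd(b) y, \; 6 \overline{b} (2byA + p\xi) \big)
\]
is injective and takes values in $L_A$. As $p \asymp R^2$, it follows that
\[
|S_b(A)|^2 \ll R^{4j} \sum_{v \in L_A} (1 + |v|/R)^{-20} \ll p^{2j} N(A).
\]
The last step holds because $L_A$ has rank at most $16$, and any ball of radius $R/2$ contains at most $N(A)$ of its points. The number of solutions of (\ref{congruence}) is therefore $\ll p^{4j^2} \E_A N(A)^{2j}$, and the result follows from Lemma \ref{lattices}.
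\end{proof}

\subsection{The second moment}
\label{moment}

\begin{proof}[Proof of Proposition \ref{second}]
Expanding the square gives
\begin{equation}
\label{expand}
\E_{q \in Q} M(q)^2 = \sum_{X, X' \in \cX^2} \frac{ \# \{ q \in Q : X \equiv q X' \bmod p \} }{|Q|}.
\end{equation}
We write $X = (x,y)$ and $X' = (x',y')$, and view their reductions as $2k \times 4$ matrices over $\F_p$. A term of (\ref{expand}) vanishes unless these matrices have the same kernel in $\F_p^4$ and the same Gram matrix. Let $\rho$ be their common rank. By (\ref{unit}), $x$ and $x'$ each have rank $2$ modulo $p$, so $\rho \in \{2,3,4\}$.

Consider the subgroup of $SO(S)$ that fixes a $\rho$-dimensional subspace of $\F_p^{2k}$ pointwise. Its Lie algebra is the space of alternating forms on the quotient, which has dimension $\binom{2k-\rho}{2}$. The subgroup is defined by a bounded number of equations of bounded degree, so it has $O(p^{\binom{2k-\rho}{2}})$ points over $\F_p$. By (\ref{vol}), a term of (\ref{expand}) of rank $\rho$ is therefore $O(p^{\rho(\rho+1)/2 - 2k\rho})$. We treat the three ranks in turn.

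\emph{Rank $4$.} Each term is $O(p^{10-8k})$, and by Lemma \ref{gram} there are $O(p^{8k-10})$ nonzero terms.

\emph{Rank $3$.} Each term is $O(p^{6-6k})$. The common kernel is spanned by a vector $(u_1, u_2) \in \F_p^2 \times \F_p^2$, and $u_2 \neq 0$ because $x$ has rank $2$. The kernel and $x$ determine $y$. Indeed, the entries of the difference of two choices of $y$ have norm at most $2R$ and annihilate $u_2$, so they vanish by (\ref{unit}). In the same way, the kernel and $x'$ determine $y'$. There are $O(p^3)$ choices for the kernel, $O(p^{2k})$ for $x$, and then $O(p^{2k-3})$ for $x'$ by Lemma \ref{gram}. The total contribution is $O(p^{6-2k})$.

\emph{Rank $2$.} Each term is $O(p^{3-4k})$. Given $X$, there are $O(p^{2k-3})$ choices for $x'$, and $y'$ is determined as before. It remains to show that there are $O(p^{2k})$ choices for $X$. Any two of the rows $(x_i, y_i) \in \cO^2$ form a matrix $M \in M_2(\cO)$ whose reduction in $M_4(\F_p)$ has rank at most $2$, so $p^2$ divides $\Nrd M$. By (\ref{hadamard}) we have $|\Nrd M| \le R^4 < p^2$, and so $M$ is singular. All the rows therefore lie on one left $D$-line in $D^2$. Suppose that a shortest nonzero vector of $\cO^2$ on this line has norm in $[\ell, 2\ell)$, where $\ell \le R$ is a power of $2$. There are $O(\ell^8)$ such lines, and each of them contains $O((R/\ell)^4)$ vectors of $\cO^2$ of norm at most $R$. The number of $X$ is thus
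\[
\ll \sum_\ell \ell^8 (R/\ell)^{4k} \ll p^{2k}.
\]

Each rank contributes $O(1)$ to (\ref{expand}). This proves the proposition, and with it Theorem \ref{main}.
\end{proof}

\end{document}
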